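\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
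\DeclareMathOperator{\spc}{sp}

\title{On the good reduction of rigid covers in the defining characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which linearly rigid Galois covers of the projective line with group in $\GL_n(\Fp)$ have good reduction at $p$. The answer is archimedean: the ramification indices must be prime to $p$, and every Frobenius conjugate of the local monodromy must be realizable by unitary matrices with product one. There is no assumption on $p$ or on the Sylow $p$-subgroups. The criterion applies to all three-point covers with group $\PSL_2(p^f)$ or $\PGL_2(p^f)$, where $p^f\geq 4$, and to all hypergeometric covers. We also show that the condition is necessary without rigidity.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Background}

Let $K$ be a complete discretely valued field of characteristic $0$ with algebraically closed residue field $k$ of characteristic $p$. Let $x_1,\ldots,x_r\in\bb{P}^1(K)$, $r\geq 3$, be points with distinct reductions. Let $U\subset \bb{P}^1_{\ov{K}}$ and $U_k\subset\bb{P}^1_k$ be their complements. Grothendieck \cite[Exp.~XIII, \S 2]{SGA1} constructed a surjection
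\[
\spc\colon \pi_1(U)\twoheadrightarrow \pi_1^t(U_k)
\]
onto the tame fundamental group. A Galois cover of $U$ with group $G$ has \emph{good reduction} if its monodromy factors through $\spc$. Equivalently, it extends to a tame $G$-cover of the projective line over the integers of a finite extension of $K$.

It is a long-standing problem to decide which covers have good reduction. A solution would be a Riemann existence theorem for tame covers in characteristic $p$ (see \cite{HOPS18} for a survey of the surrounding questions). The reduction is good if $p\nmid |G|$, and bad if $p$ divides a ramification index. In between, results are known in special situations. For three-point covers, Raynaud \cite{Ray99} gave a sufficient condition when $p$ exactly divides $|G|$, and Wewers \cite{Wew03} described the stable model in that case. Obus \cite{Obu17} extended Raynaud's criterion to cyclic Sylow $p$-subgroups. Bouw-Wewers \cite{BW04} treated $G=\PSL_2(p)$ by means of hypergeometric differential equations, and Osserman \cite{Oss08} treated genus zero covers with a single ramified point over each branch point. Congruence covers of arithmetic triangle curves can be studied as Shimura curves \cite{Car86}.

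In this paper, we solve the problem for linearly rigid covers in the defining characteristic. Linear rigidity is the standard tool for realizing classical groups as Galois groups (see \cite{Bel79}, \cite{SV99}, \cite{DR00}), and these groups rarely have cyclic Sylow $p$-subgroups. Away from the defining characteristic, one can use Katz's integral models of rigid $\ell$-adic local systems \cite[Chapter 5]{Kat96}. Those models require $\ell\neq p$.

\subsection{Good reduction of rigid covers}

Let $\rho\colon\pi_1(U)\to\GL_n(\Fp)$ be a representation, and let $g_i$ generate the image of an inertia group $I_i$ at $x_i$. We call $\rho$ \emph{rigid} if it is irreducible and
\[
\sum_{i=1}^r \bigl(n^2-\dim Z(g_i)\bigr)=2n^2-2,
\]
where $Z(g_i)$ is the centralizer in the matrix algebra. For irreducible $\rho$, this is equivalent to linear rigidity \cite{SV99}. We say that $\rho$ has good reduction if the Galois cover with group $\operatorname{Im}\rho$ does.

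The group of characters $I_i\to k^\times$ is canonically $\bb{Z}_{(p)}/\bb{Z}$. If each $g_i$ has order prime to $p$, then $\rho|_{I_i}$ is therefore described by a multiset $\Theta_i$ of $n$ elements of $\bb{Z}_{(p)}/\bb{Z}$. We call $\Theta=(\Theta_1,\ldots,\Theta_r)$ the \emph{type} of $\rho$. A type is \emph{unitary} if there are unitary complex matrices $A_1,\ldots,A_r$ with $A_1\cdots A_r=1$ such that $A_i$ has eigenvalues $\exp(2\pi\sqrt{-1}\,\theta)$, $\theta\in\Theta_i$.

\begin{thmi}[Theorem \ref{thm:main}]\label{thmi:main}
A rigid representation $\rho\colon\pi_1(U)\to\GL_n(\Fp)$ has good reduction if and only if each $g_i$ has order prime to $p$ and the type $p^j\Theta$ is unitary for every $j\geq 0$.
\end{thmi}

Only finitely many types $p^j\Theta$ occur, and unitarity is decided by an explicit finite list of linear inequalities (\cite{AW98}, \cite{Bel01}). So the criterion is effective. It also does not depend on the position of the branch points, although the group $\pi_1^t(U_k)$ does \cite{Tam03}.

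Every three-point cover with group $\PSL_2(q)$ or $\PGL_2(q)$, where $q\geq4$ is a power of $p$, comes from an irreducible representation into $\SL_2(\Fp)$. Let $\|\theta\|$ denote the distance from $\theta$ to $\bb{Z}$.

\begin{cori}[Corollaries \ref{cor:SL2} and \ref{cor:density}]
Let $r=3$ and let $\rho\colon \pi_1(U)\to\SL_2(\Fp)$ be irreducible, with each $g_i$ of order prime to $p$ and $\Theta_i=\{\pm\theta_i\}$. The cover attached to the projectivization of $\rho$ has good reduction if and only if, for every $j\geq0$, the numbers $\|p^j\theta_1\|$, $\|p^j\theta_2\|$, $\|p^j\theta_3\|$ satisfy the triangle inequalities and have sum at most $1$.

For fixed $f$, the proportion of trace triples in $\bb{F}_{p^f}^3$ that give good reduction tends to $3^{-f}$ as $p\to\infty$.
\end{cori}

In higher rank, the basic examples are the \emph{hypergeometric} representations. These are the irreducible ones for which $r=3$, $n\geq2$ and $g_2-1$ has rank one. Let $\alpha$ and $\beta$ be the multisets of exponents of the semisimple parts of $g_1$ and $g_3^{-1}$.

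\begin{cori}[Corollary \ref{cor:hyper}]
A hypergeometric representation has good reduction if and only if $p^j\alpha$ and $p^j\beta$ interlace on $\bb{R}/\bb{Z}$ for every $j\geq0$.
\end{cori}

Beukers-Heckman \cite{BH89} showed that a complex hypergeometric group is finite exactly when all Galois conjugates of its parameters interlace. Our condition is the same one, restricted to a decomposition group. Interlacing is also known to govern the vanishing of $p$-curvature (\cite[\S 6]{Kat72}, \cite[\S4]{BH89}). In the same spirit, we show that a rigid three-point cover has good reduction at \emph{all} places above $p$ only if its group is a quotient of a finite subgroup of $\GL_n(\bb{C})$ (Corollary \ref{cor:allplaces}).

\subsection{Representations of the tame fundamental group}

Theorem \ref{thmi:main} follows from a statement in characteristic $p$. We call a type \emph{rigid} if it is the type of a rigid tuple of complex matrices (Definition \ref{defi:types}).

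\begin{thmi}[Theorems \ref{thm:necessary} and \ref{thm:existence}]\label{thmi:tame}
Let $\Theta$ be a type with entries in $\bb{Z}_{(p)}/\bb{Z}$.
\begin{enumerate}
\item If some representation $\pi_1^t(U_k)\to\GL_n(\Fp)$ has type $\Theta$, then $p^j\Theta$ is unitary for every $j\geq 0$.
\item If $\Theta$ is rigid and $p^j\Theta$ is unitary for every $j\geq0$, then $\pi_1^t(U_k)$ has a representation of type $\Theta$. It is irreducible and unique up to isomorphism.
\end{enumerate}
\end{thmi}

Part (1) restricts the ramification of every tame cover, through each modular representation of its group. For non-rigid covers we prove only this necessary condition, so the general problem remains open. We also do not describe the stable model when the reduction is bad.

The proof does not use stable models. By Lang's theorem, representations of $\pi_1^t(U_k)$ over $\Fp$ come from Frobenius-periodic orbifold bundles (\cite{Kat73}, \cite{LS77}). By the work of Mehta and Seshadri, unitarity amounts to the existence of a semistable bundle. The difficulty is that Frobenius pullback may destroy semistability. We overcome it by applying Katz's Euler characteristic argument for rigidity \cite[Theorem 1.1.2]{Kat96} to the de Rham complex in characteristic $p$. The idea that rigidity forces periodicity under Frobenius appears in the work of Esnault-Groechenig \cite{EG20}, for Higgs-de Rham flows and large $p$.

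\subsection*{The structure of the paper}
Section \ref{sec:tuples} collects the linear algebra of rigid tuples. In Section \ref{sec:bundles}, we interpret unitarity in terms of equivariant bundles in characteristic $p$. In Section \ref{sec:frob}, we study the Frobenius pullback of rigid bundles and prove Theorems \ref{thmi:main} and \ref{thmi:tame}. Section \ref{sec:app} contains the applications to three-point covers.

\subsection*{Notation}
We keep $K$, $k$, $x_i$, $U$ and $U_k$ as above. This is no restriction in characteristic $p$, since points of $\bb{P}^1(k)$ lift to the Witt ring $W(k)$. We regard $\Fp$ as a subfield of $k$. Representations of profinite groups over $\Fp$ are continuous, so they have finite image. For $\theta\in\bb{R}/\bb{Z}$, we write $\langle\theta\rangle$ for its representative in $[0,1)$.

\section{Preliminaries on rigid tuples}\label{sec:tuples}

\subsection{Tuples and types}

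In this section, a \emph{tuple} over a field $L$ is a sequence $g_1,\ldots,g_r\in\GL_n(L)$ with $g_1\cdots g_r=1$. It is \emph{rigid} if it is absolutely irreducible and
\begin{equation}\label{eq:rigid}
\sum_{i=1}^r\bigl(n^2-\dim Z(g_i)\bigr)=2n^2-2.
\end{equation}

\begin{lem}[{\cite[Theorem 1.1.2]{Kat96}, \cite{SV99}}]\label{lem:Katz}
Let $(g_i)$ and $(g_i')$ be tuples over an algebraically closed field. Suppose that $(g_i)$ is rigid and that $g_i'$ is conjugate to $g_i$ for each $i$. Then the two tuples are simultaneously conjugate.
\end{lem}
\begin{proof}
Let $V$ and $V'$ be the corresponding representations of $\Gamma=\langle\gamma_1,\ldots,\gamma_r\mid\gamma_1\cdots\gamma_r\rangle$, and let $M=\Hom(V,V')$. Scott's inequality \cite[Theorem 1]{Sco77} states that
\[
\sum_i\codim M^{\gamma_i}\geq 2\dim M-\dim M^\Gamma-\dim (M^\vee)^\Gamma.
\]
The left-hand side is $2n^2-2$. Hence there is a nonzero $\Gamma$-map $V\to V'$ or $V'\to V$. It is an isomorphism because $V$ is irreducible and $\dim V=\dim V'$.
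\end{proof}

\begin{defi}\label{defi:types}
A \emph{type} of rank $n$ is a sequence $\Theta=(\Theta_1,\ldots,\Theta_r)$ of multisets of $n$ elements of $\bb{Q}/\bb{Z}$. A complex tuple has type $\Theta$ if each $g_i$ is diagonalizable with eigenvalues $\exp(2\pi\sqrt{-1}\,\theta)$, $\theta\in\Theta_i$. The type $\Theta$ is \emph{rigid} if some rigid complex tuple has type $\Theta$. It is \emph{unitary} if some tuple of unitary matrices has type $\Theta$.
\end{defi}

The sum of two types is formed by taking the union of multisets for each $i$. A sum of unitary types is unitary. By complex conjugation, $\Theta$ is unitary if and only if $-\Theta$ is.

\begin{lem}\label{lem:types}
Let $\Theta$ be a rigid type with $N\Theta=0$.
\begin{enumerate}
\item The type $u\Theta$ is rigid for every $u\in(\bb{Z}/N)^\times$.
\item The type $\Theta$ is not a sum of two unitary types of positive rank.
\end{enumerate}
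\end{lem}
\begin{proof}
For (1), apply an automorphism of $\bb{C}$ that raises the $N$-th roots of unity to the $u$-th power. A decomposition as in (2) would give a reducible tuple of type $\Theta$, contrary to Lemma \ref{lem:Katz}.
\end{proof}

\subsection{The type of a modular representation}

Let $N$ be prime to $p$, and let $I_i$ be an inertia group at $x_i$ in $\pi_1(U)$ or in $\pi_1^t(U_k)$. Its action on an $N$-th root of a local parameter defines a surjection
\[
\psi_N\colon I_i\to\mu_N(k)\subset\Fp^\times.
\]
In characteristic $0$, we use here the reduction isomorphism $\mu_N(K)\cong\mu_N(k)$. The map $\spc$ sends inertia groups onto inertia groups and is compatible with $\psi_N$. By the Riemann existence theorem, $\pi_1(U)$ is the profinite group generated by elements $\gamma_1,\ldots,\gamma_r$ subject to $\gamma_1\cdots\gamma_r=1$. Here $\gamma_i$ generates $I_i$, and $\zeta_N=\psi_N(\gamma_i)$ is independent of $i$.

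\begin{defi}
Let $\rho$ be a representation of $\pi_1(U)$ or $\pi_1^t(U_k)$ over $\Fp$ such that each $\rho(I_i)$ has order dividing $N$. The \emph{type} $\Theta$ of $\rho$ is defined by
\[
\rho|_{I_i}\cong\bigoplus_{\theta\in\Theta_i}\psi_N^{N\theta},\qquad \Theta_i\subset\tfrac1N\bb{Z}/\bb{Z}.
\]
\end{defi}

The type does not depend on $N$, and it is unchanged by pullback along $\spc$.

\begin{prop}\label{prop:lift}
Let $\rho\colon\pi_1(U)\to\GL_n(\Fp)$ be rigid, with each $g_i=\rho(\gamma_i)$ of order dividing $N$, and let $\Theta$ be its type. For a suitable power $q$ of $p$, the tuple $(g_i)$ lifts to a tuple $(\tilde g_i)$ in $\GL_n(W(\bb{F}_q))$ with the following property. Under any embedding $W(\bb{F}_q)\to\bb{C}$, it becomes a rigid tuple of type $u\Theta$ for some $u\in(\bb{Z}/N)^\times$. In particular, $\Theta$ is rigid.
\end{prop}
\begin{proof}
Choose $q\equiv 1\pmod N$ so that $g_i=h_it_ih_i^{-1}$ with $h_i,t_i\in\GL_n(\bb{F}_q)$ and $t_i$ diagonal. Let $[t_i]$ be the Teichm\"uller lift of $t_i$. Since $\prod\det[t_i]=1$, we have a morphism of smooth $W(\bb{F}_q)$-schemes
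\[
m\colon\GL_n^r\to\SL_n,\qquad (y_i)\mapsto\prod_i y_i[t_i]y_i^{-1}.
\]
The image of its differential at $(h_i)$ is
\[
\sum_i\Ad(g_1\cdots g_{i-1})\bigl(1-\Ad(g_i)\bigr)\mathfrak{gl}_n.
\]
The orthogonal complement of this space under the trace form is the common centralizer of the elements $(g_1\cdots g_{i-1})g_i(g_1\cdots g_{i-1})^{-1}$. These elements generate $\operatorname{Im}\rho$, so the complement consists of the scalars. Thus the image has dimension $n^2-1$, and $m$ is smooth at $(h_i)$.

By Hensel's lemma, $(h_i)$ lifts to a point $(\tilde h_i)$ of $m^{-1}(1)$. Put $\tilde g_i=\tilde h_i[t_i]\tilde h_i^{-1}$. These matrices generate the full matrix algebra, because their reductions do. They satisfy \eqref{eq:rigid}, because the eigenvalue multiplicities are unchanged. An embedding into $\bb{C}$ sends $[\zeta_N]$ to $\exp(2\pi\sqrt{-1}\,u/N)$ for some unit $u$, and then the type is $u\Theta$. The last claim follows from Lemma \ref{lem:types} (1).
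\end{proof}

\section{Unitary types and equivariant bundles}\label{sec:bundles}

\subsection{Equivariant bundles}

In this section, we realize orbifold bundles on $\bb{P}^1$ as equivariant bundles on an auxiliary curve. Fix $N\geq4$ prime to $p$. All types in this section are killed by $N$.

Choose a coordinate $t$ such that all $x_i$ lie in $O_K$. Let $\pi\colon\cl{C}\to\bb{P}^1_{O_K}$ be the normalization in the field generated by the $N$-th roots of
\[
(t-x_i)/(t-x_r),\qquad 1\leq i<r.
\]
Then $\cl{C}$ is a smooth projective curve over $O_K$ with geometrically connected fibers of genus at least $2$. The cover $\pi$ is Galois with group $H\cong(\bb{Z}/N)^{r-1}$, whose order is prime to $p$. It has ramification index $N$ over each $x_i$ and is \'etale elsewhere.

Let $C$ be a geometric fiber of $\cl{C}$. By an \emph{$H$-bundle} we mean an $H$-equivariant vector bundle on $C$. If $c\in C$ lies over $x_i$, its stabilizer acts on the cotangent line at $c$ by a faithful character $\psi_c$. An $H$-bundle $E$ has \emph{type} $\Theta$ if
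\[
E_c\cong\bigoplus_{\theta\in\Theta_i}\psi_c^{N\theta}
\]
for all $i$ and all $c$ over $x_i$. The type is locally constant in families. An $H$-bundle of degree zero is \emph{stable} (resp.\ \emph{semistable}) if every nonzero proper $H$-subbundle has degree $<0$ (resp.\ $\leq0$). Since the maximal destabilizing subbundle is unique, an $H$-bundle is semistable if and only if its underlying bundle is.

For an $H$-bundle $M$, put
\[
\chi_H(M)=\dim H^0(C,M)^H-\dim H^1(C,M)^H.
\]

\begin{lem}\label{lem:RR}
Let $E$ and $E'$ be $H$-bundles of degree zero with the same rigid type $\Theta$. Then $\chi_H(E^\vee\otimes E')=1$.
\end{lem}
\begin{proof}
Let $M$ be an $H$-bundle of type $\Xi$, and let $M_0=(\pi_*M)^H$. Since $|H|$ is invertible, we have $\chi_H(M)=\chi(\bb{P}^1,M_0)$. At a point $c$ over $x_i$, choose a local parameter $s$ with character $\psi_c$ and a local basis $(e_\xi)_{\xi\in\Xi_i}$ of $M$ with characters $\psi_c^{N\xi}$. The invariant sections are generated by the elements $s^{N\langle-\xi\rangle}e_\xi$. Comparing degrees in $\pi^*M_0\subset M$, we obtain
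\[
\chi_H(M)=\rk M+\frac{\deg M}{|H|}-\sum_i\sum_{\xi\in\Xi_i}\langle-\xi\rangle.
\]
For $M=E^\vee\otimes E'$, the multiset $\Xi_i$ consists of all differences of two elements of $\Theta_i$. Let $(g_i)$ be a rigid complex tuple of type $\Theta$. Exactly $n^2-\dim Z(g_i)$ of these differences are nonzero, and $\langle\xi\rangle+\langle-\xi\rangle=1$ for $\xi\neq0$. By \eqref{eq:rigid}, the double sum is $n^2-1$.
\end{proof}

\subsection{Semistable bundles in characteristic $p$}

Suppose first that $C$ is a complex fiber. The lifts of elements of $H$ to the universal cover of $C(\bb{C})$ form the group
\[
\Gamma_N=\langle\gamma_1,\ldots,\gamma_r\mid\gamma_1^N,\ldots,\gamma_r^N,\ \gamma_1\cdots\gamma_r\rangle.
\]
A complex tuple of type $\Theta$ is a representation of $\Gamma_N$, and so it defines a flat $H$-bundle of type $\Theta$. Here and in Section \ref{sec:frob}, we normalize monodromy so that the types agree. The opposite convention replaces $\Theta$ by $-\Theta$, which affects neither rigidity nor unitarity.

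\begin{thm}[{\cite{Ses70}, \cite[\S1]{MS80}}]\label{thm:MS}
Over $\bb{C}$, the $H$-bundles attached to unitary representations of $\Gamma_N$ are exactly the direct sums of stable $H$-bundles of degree zero.
\end{thm}

We transfer this to the special fiber $C_k$.

\begin{prop}\label{prop:unitary}
A type $\Theta$ is unitary if and only if $C_k$ carries a semistable $H$-bundle of degree zero and type $\Theta$.
\end{prop}
\begin{proof}
Let $K_0\subset\ov{K}$ be the algebraic closure of $\bb{Q}(x_1,\ldots,x_r)$. The geometric generic fiber of $\cl{C}$ and its $H$-action are defined over $K_0$. For an algebraically closed field $L\supset K_0$, the existence of a semistable $H$-bundle of degree zero and type $\Theta$ on $C_L$ does not depend on $L$. This follows from spreading out and the openness of semistability. Taking $L=\bb{C}$ and passing to the graded object of a Jordan-H\"older filtration, we see from Theorem \ref{thm:MS} that such a bundle exists on $C_{\ov{K}}$ if and only if $\Theta$ is unitary. It remains to compare $C_{\ov{K}}$ with $C_k$.

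Let $E$ be such a bundle on $C_k$. As $p\nmid|H|$, the obstructions to deforming $E$ equivariantly lie in $H^2(C_k,E^\vee\otimes E)^H=0$. By Grothendieck's existence theorem, $E$ lifts to an equivariant bundle on $\cl{C}$. Its generic fiber has the same degree and type, and it is semistable by openness.

Conversely, let $E$ be such a bundle on $C_{\ov{K}}$. After a finite extension of $K$, it is defined over $K$. Take a coherent extension to $\cl{C}$ inside $E$, sum its $H$-translates, and pass to the double dual. This gives an equivariant bundle $\cl{E}$ on the regular surface $\cl{C}$. If $\cl{E}_k$ is not semistable, replace $\cl{E}$ by the preimage of the maximal destabilizing subbundle of $\cl{E}_k$. That subbundle is preserved by $H$, so the new bundle is again equivariant. Langton's theorem (\cite{Lan75}, \cite[Theorem 2.B.1]{HL10} and its proof) says that this process stops. The final special fiber is semistable of degree zero and type $\Theta$.
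\end{proof}

\begin{cor}\label{cor:stable}
If $\Theta$ is rigid and unitary, then $C_k$ carries a stable $H$-bundle $E_\Theta$ of degree zero and type $\Theta$. It is unique up to isomorphism.
\end{cor}
\begin{proof}
Let $E$ be a semistable bundle given by Proposition \ref{prop:unitary}. Suppose that it has a nonzero proper $H$-subbundle $E_1$ of degree zero. Then $E_1$ and $E/E_1$ are semistable, so their types are unitary by the same proposition. This contradicts Lemma \ref{lem:types} (2). Hence $E$ is stable. Any two such bundles are related by a nonzero equivariant map by Lemma \ref{lem:RR}, and this map is an isomorphism by stability.
\end{proof}

\section{Frobenius pullback of rigid bundles}\label{sec:frob}

In this section, $C=C_k$ and $F\colon C\to C$ is the absolute Frobenius. It commutes with $H$. If $E$ is an $H$-bundle of degree zero and type $\Theta$, then $F^*E$ is an $H$-bundle of degree zero and type $p\Theta$.

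\subsection{Rigidity of connections}

A \emph{flat $H$-bundle} is an $H$-bundle with an $H$-invariant connection. A flat $H$-bundle of degree zero is \emph{$\nabla$-stable} if every nonzero proper horizontal $H$-subbundle has negative degree. Frobenius pullback need not preserve stability, but it always produces $\nabla$-stable objects.

\begin{lem}\label{lem:conn}
Let $E$ be a stable $H$-bundle of degree zero.
\begin{enumerate}
\item The bundle $E$ admits an $H$-invariant connection, for which it is $\nabla$-stable.
\item The bundle $F^*E$ is $\nabla$-stable for its canonical connection.
\end{enumerate}
\end{lem}
\begin{proof}
The Atiyah class of $E$ lies in $H^1(C,E^\vee\otimes E\otimes\Omega_C)^H$. By Serre duality and stability, this space is dual to $H^0(C,E^\vee\otimes E)^H=k\cdot\mathrm{id}$. The pairing of the Atiyah class with $\mathrm{id}$ is, up to sign, the image of $\deg E=0$ in $k$. So $E$ admits a connection, and averaging over $H$ makes it invariant. Stability implies $\nabla$-stability, which proves (1).

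By Cartier descent \cite[Theorem 5.1]{Kat70}, the map $E_1\mapsto F^*E_1$ is a bijection from subbundles of $E$ to horizontal subbundles of $F^*E$. It is compatible with $H$ and multiplies degrees by $p$. This proves (2).
\end{proof}

\begin{prop}\label{prop:deRham}
Any two $\nabla$-stable flat $H$-bundles $E$, $E'$ of degree zero with the same rigid type are isomorphic.
\end{prop}
\begin{proof}
Let $M=E^\vee\otimes E'$ with the induced connection. Let $h^i(M)$ be the dimension of the $H$-invariant part of the $i$-th hypercohomology of $M\to M\otimes\Omega_C$. By Serre duality and Lemma \ref{lem:RR},
\[
h^0(M)-h^1(M)+h^2(M)=\chi_H(M)-\chi_H(M\otimes\Omega_C)=\chi_H(M)+\chi_H(M^\vee)=2.
\]
The second hypercohomology is the cokernel of $\nabla\colon H^1(C,M)\to H^1(C,M\otimes\Omega_C)$. Since exact forms have no residues, the Serre dual of this map is
\[
-\nabla\colon H^0(C,M^\vee)\to H^0(C,M^\vee\otimes\Omega_C).
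\]
Hence $h^2(M)=h^0(M^\vee)$, and $h^0(M)+h^0(M^\vee)\geq2$. After exchanging $E$ and $E'$ if necessary, we get a nonzero horizontal equivariant map $\varphi\colon E\to E'$.

The kernel of $\varphi$ and the saturation of its image are horizontal $H$-subbundles. If the kernel were nonzero, it would have negative degree. The saturated image would then have positive degree, which is impossible in $E'$. So $\varphi$ is injective. As $E$ and $E'$ have the same rank and degree, $\varphi$ is an isomorphism.
\end{proof}

\begin{cor}\label{cor:Frob}
Let $\Theta$ be a rigid type with $N\Theta=0$. If $\Theta$ and $p\Theta$ are unitary, then $F^*E_\Theta\cong E_{p\Theta}$ as $H$-bundles.
\end{cor}
\begin{proof}
The type $p\Theta$ is rigid by Lemma \ref{lem:types} (1), so $E_{p\Theta}$ is defined. By Lemma \ref{lem:conn}, both $F^*E_\Theta$ and $E_{p\Theta}$ underlie $\nabla$-stable flat $H$-bundles of degree zero and type $p\Theta$. Now apply Proposition \ref{prop:deRham}.
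\end{proof}

\subsection{Proofs of the main theorems}

Let $q=p^f$. We use the following form of Lang's theorem (\cite[Proposition 4.1.1]{Kat73}, \cite{LS77}). The functor
\[
\cl{V}\mapsto\cl{V}\otimes_{\bb{F}_q}\cl{O}_C
\]
is an equivalence from \'etale $\bb{F}_q$-local systems on $C$ to vector bundles $E$ equipped with an isomorphism $(F^f)^*E\cong E$. It is compatible with pullback by $H$, so it induces an equivalence on $H$-equivariant objects.

By descent and Abhyankar's lemma, $H$-equivariant $\bb{F}_q$-local systems on $C$ are the same as $\bb{F}_q$-representations of $\pi_1^t(U_k)$ whose local monodromies have order dividing $N$. The fiber of $\cl{V}\otimes_{\bb{F}_q}\cl{O}_C$ at $c$ is $\cl{V}_c\otimes_{\bb{F}_q}k$. So a representation $\rho$ and its $H$-bundle $E(\rho)$ have the same type. The bundle $E(\rho)$ does not change when $\bb{F}_q$ is enlarged. It becomes trivial on a finite \'etale cover of $C$, so it is semistable of degree zero.

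\begin{thm}\label{thm:necessary}
If $\rho\colon\pi_1^t(U_k)\to\GL_n(\Fp)$ has type $\Theta$, then $p^j\Theta$ is unitary for every $j\geq0$.
\end{thm}
\begin{proof}
Choose $N\geq4$ prime to $p$ with $N\Theta=0$. Raising the matrix entries of $\rho$ to the power $p^j$ gives a representation $\rho_j$ of type $p^j\Theta$. Apply Proposition \ref{prop:unitary} to $E(\rho_j)$.
\end{proof}

\begin{thm}\label{thm:existence}
Let $\Theta$ be a rigid type with entries in $\bb{Z}_{(p)}/\bb{Z}$ such that $p^j\Theta$ is unitary for every $j\geq0$. Then $\pi_1^t(U_k)$ has a representation over $\Fp$ of type $\Theta$. It is irreducible and unique up to isomorphism.
\end{thm}
\begin{proof}
Choose $N\geq 4$ prime to $p$ with $N\Theta=0$, and $f\geq1$ with $p^f\equiv1\pmod N$. Applying Corollary \ref{cor:Frob} to $\Theta,p\Theta,\ldots,p^{f-1}\Theta$, we get an isomorphism of $H$-bundles
\[
(F^f)^*E_\Theta\cong E_{p^f\Theta}=E_\Theta.
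\]
Hence $E_\Theta\cong E(\rho)$ for a representation $\rho$ of type $\Theta$. A subrepresentation of $\rho$ over $\Fp$ gives an $H$-subbundle of $E_\Theta$ of degree zero. Since $E_\Theta$ is stable, $\rho$ is irreducible.

The tuple $(\rho(\spc\gamma_i))$ satisfies \eqref{eq:rigid}, because $\Theta$ determines the centralizer dimensions. Uniqueness now follows from Lemma \ref{lem:Katz} and the surjectivity of $\spc$.
\end{proof}

\begin{thm}\label{thm:main}
A rigid representation $\rho\colon\pi_1(U)\to\GL_n(\Fp)$ has good reduction if and only if each $\rho(\gamma_i)$ has order prime to $p$ and, for the type $\Theta$ of $\rho$, every $p^j\Theta$ is unitary.
\end{thm}
\begin{proof}
The conditions are necessary by tameness and Theorem \ref{thm:necessary}. Suppose that they hold. By Proposition \ref{prop:lift}, the type $\Theta$ is rigid. Theorem \ref{thm:existence} therefore gives a representation $\rho'$ of $\pi_1^t(U_k)$ of type $\Theta$. For each $i$, the matrices $\rho(\gamma_i)$ and $\rho'(\spc\gamma_i)$ are semisimple with the same eigenvalues. By Lemma \ref{lem:Katz}, we have $\rho\cong\rho'\circ\spc$.
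\end{proof}

The same criterion applies to projective representations.

\begin{lem}\label{lem:proj}
A representation $\rho\colon\pi_1(U)\to\GL_n(\Fp)$ has good reduction if and only if its projectivization does.
\end{lem}
\begin{proof}
One direction is clear. Suppose that the cover $V\to U$ attached to the projectivization has good reduction $V_k\to U_k$. Then $\ker(\spc)$ is contained in $\pi_1(V)$, and it equals the kernel of $\pi_1(V)\to\pi_1^t(V_k)$. The latter map is an isomorphism on maximal prime-to-$p$ quotients \cite[Exp.~XIII, \S2]{SGA1}. On $\pi_1(V)$, the representation $\rho$ takes values in the scalars $\Fp^\times$, which have order prime to $p$. So $\rho$ is trivial on $\ker(\spc)$.
\end{proof}

\section{Three-point covers}\label{sec:app}

In this section, $r=3$ and $g_i=\rho(\gamma_i)$.

\subsection{Covers with group $\PSL_2(q)$ and $\PGL_2(q)$}

Since $\pi_1(U)$ is free, every homomorphism to $\PGL_2(\Fp)$ lifts to $\SL_2(\Fp)$. The lift is irreducible if the image is $\PSL_2(q)$ or $\PGL_2(q)$ with $q\geq4$, because these groups are not solvable. Let $T\subset[0,\frac12]^3$ be the tetrahedron
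\[
T=\{(a_1,a_2,a_3) : |a_1-a_2|\leq a_3\leq a_1+a_2,\ a_1+a_2+a_3\leq1\}.
\]

\begin{cor}\label{cor:SL2}
Let $\rho\colon\pi_1(U)\to\SL_2(\Fp)$ be irreducible. Its projectivization has good reduction if and only if each $g_i$ has order prime to $p$ and, writing $\Theta_i=\{\pm\theta_i\}$, we have
\[
(\|p^j\theta_1\|,\|p^j\theta_2\|,\|p^j\theta_3\|)\in T\qquad\text{for every } j\geq0.
\]
\end{cor}
\begin{proof}
No $g_i$ is scalar, since otherwise the image would be abelian. So $\dim Z(g_i)=2$ and $\rho$ is rigid. Regard $\SU(2)$ as the unit $3$-sphere. The matrices with eigenvalues $\exp(\pm2\pi\sqrt{-1}\,\theta)$ are the points at distance $2\pi\|\theta\|$ from $1$. Thus $\Theta$ is unitary if and only if there is a spherical triangle, possibly degenerate, with sides $2\pi\|\theta_i\|$. This is the condition $(\|\theta_i\|)_i\in T$. The claim follows from Theorem \ref{thm:main} and Lemma \ref{lem:proj}.
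\end{proof}

\begin{exa}
Let $p\nmid42$, and consider Macbeath's Hurwitz curves \cite{Mac69}. They have ramification indices $(2,3,7)$ and group $\PSL_2(q)$, where $q=p$ if $p\equiv\pm1\pmod7$ and $q=p^3$ otherwise. We may choose the lift so that $(\theta_1,\theta_2,\theta_3)=(\frac14,\frac13,\frac a7)$. The criterion becomes $\frac1{12}\leq\|p^ja/7\|\leq\frac5{12}$, that is, $p^ja\not\equiv\pm3\pmod7$. If $q=p$, two of the three covers have good reduction over $K$. If $q=p^3$, the reduction is bad. This agrees with the description of these curves as Shimura curves.
\end{exa}

Recall from \cite{Mac69} that every triple $(t_1,t_2,t_3)\in\bb{F}_q^3$ with $t_1^2+t_2^2+t_3^2-t_1t_2t_3\neq4$ is the triple of traces of an irreducible tuple in $\SL_2(\Fp)$. This tuple is unique up to conjugacy.

\begin{cor}\label{cor:density}
Fix $f\geq1$ and let $q=p^f$. The number of such trace triples for which the cover has good reduction is $(3^{-f}+o(1))\,q^3$ as $p\to\infty$.
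\end{cor}
\begin{proof}
We may ignore $O(q^2)$ triples. A trace $t\neq\pm2$ corresponds to a pair $\pm\theta$ in one of the two groups $A_\pm=\frac1{q\pm1}\bb{Z}/\bb{Z}$, and at most four elements of these groups do not arise. Since $p^f\theta=\pm\theta$, only the conditions with $0\leq j<f$ matter.

For a fixed nonzero $(m_j)\in\bb{Z}^f$ and large $p$, we have $0<|\sum_{j=0}^{f-1}m_jp^j|<q-1$. By Weyl's criterion, the points $(\theta,p\theta,\ldots,p^{f-1}\theta)$ with $\theta\in A_\pm$ equidistribute in $(\bb{R}/\bb{Z})^f$, for either sign. Finally, $T$ occupies one third of the cube $[0,\frac12]^3$.
\end{proof}

\subsection{Hypergeometric covers}

Let $\rho$ be hypergeometric. Let $\alpha$ and $\beta$ be the multisets in $\bb{Z}_{(p)}/\bb{Z}$ such that the eigenvalues of $g_1$ and $g_3^{-1}$ are $\zeta_N^{N\theta}$ for $\theta\in\alpha$ and $\theta\in\beta$, respectively. Two multisets of size $n$ \emph{interlace} if together they consist of $2n$ distinct points that alternate on $\bb{R}/\bb{Z}$.

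We use the following facts from \cite[Theorem 3.5 and Corollary 4.7]{BH89}. Disjoint multisets of size $n$ in $\bb{R}/\bb{Z}$ are the parameters of a complex hypergeometric tuple, which is unique up to conjugacy. That tuple is conjugate to a unitary one if and only if the parameters interlace.

\begin{cor}\label{cor:hyper}
The representation $\rho$ has good reduction if and only if $p^j\alpha$ and $p^j\beta$ interlace for every $j\geq0$.
\end{cor}
\begin{proof}
An eigenspace of $g_1$ or $g_3$ of dimension at least $2$ would meet $\ker(g_2-1)$ and give an invariant line. So $\dim Z(g_1)=\dim Z(g_3)=n$. Moreover, $\dim Z(g_2)=(n-1)^2+1$. Hence $\rho$ is rigid.

Suppose that $\rho$ has good reduction. By Theorem \ref{thm:main}, there is a unitary tuple of type $p^j\Theta$. This type is rigid by Proposition \ref{prop:lift} and Lemma \ref{lem:types}, so the tuple is irreducible by Lemma \ref{lem:Katz}. It is therefore hypergeometric, and its parameters $p^j\alpha$ and $p^j\beta$ interlace.

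Conversely, suppose that $p^j\alpha$ and $p^j\beta$ interlace for all $j$. Then $g_1$ and $g_3$ have distinct eigenvalues. The difference $\sum_{\theta\in\beta}\theta-\sum_{\theta\in\alpha}\theta$ is the total length of $n$ disjoint arcs that do not cover the circle, so it is nonzero in $\bb{R}/\bb{Z}$. Thus $\det g_2\neq1$, and $g_2$ is semisimple as well. So each $g_i$ has order prime to $p$. The complex hypergeometric tuple with parameters $p^j\alpha$, $p^j\beta$ has type $p^j\Theta$ and is conjugate to a unitary one. The claim follows from Theorem \ref{thm:main}.
\end{proof}

\subsection{Variation of the place}

Finally, let $\rho$ be a rigid representation of $\pi_1(\bb{P}^1_{\ov{\bb{Q}}}\setminus\{0,1,\infty\})$ over $\Fp$. Suppose that its local monodromies have order dividing $N$, where $p\nmid N$. Each embedding $\iota\colon\ov{\bb{Q}}\to\ov{K}$ gives a representation of $\pi_1(U)$, with a type $\Theta_\iota$. Changing $\iota$ changes the identification $\mu_N(\ov{\bb{Q}})\cong\mu_N(k)$, and every identification occurs. So the types $\Theta_\iota$ form one full orbit under $(\bb{Z}/N)^\times$.

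\begin{cor}\label{cor:allplaces}
The representation $\rho$ has good reduction for every $\iota$ if and only if the lifted tuple $(\tilde g_i)$ of Proposition \ref{prop:lift} generates a finite group. In that case, $\operatorname{Im}\rho$ has an abelian normal subgroup whose index is bounded in terms of $n$ alone.
\end{cor}
\begin{proof}
Regard $(\tilde g_i)$ as a complex tuple. Its conjugates under $\operatorname{Aut}(\bb{C})$ have the types $\Theta_\iota$. By Theorem \ref{thm:main} and Lemma \ref{lem:Katz}, the reduction is good for every $\iota$ if and only if each of these conjugates preserves a positive definite Hermitian form. This certainly holds if the group is finite.

For the converse, we use the integrality theorem: a rigid complex tuple of elements of finite order is conjugate to a tuple over the ring of integers of a number field (\cite[Theorem 8.4.1]{Kat96}, \cite[Theorem 1.1]{EG18}). The group it generates is bounded at every archimedean place, so it is finite. The last claim follows from Jordan's theorem, since $\operatorname{Im}\rho$ is a quotient of this finite subgroup of $\GL_n(\bb{C})$.
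\end{proof}

\begin{thebibliography}{HOPS18}
\footnotesize

\bibitem[AW98]{AW98} S.~Agnihotri and C.~Woodward, \emph{Eigenvalues of products of unitary matrices and quantum Schubert calculus}, Math. Res. Lett. \textbf{5} (1998), 817--836.

\bibitem[Bel79]{Bel79} G.~V.~Belyi, \emph{Galois extensions of a maximal cyclotomic field}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979), 267--276.

\bibitem[Blk01]{Bel01} P.~Belkale, \emph{Local systems on $\bb{P}^1-S$ for $S$ a finite set}, Compositio Math. \textbf{129} (2001), 67--86.

\bibitem[BH89]{BH89} F.~Beukers and G.~Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. \textbf{95} (1989), 325--354.

\bibitem[BW04]{BW04} I.~Bouw and S.~Wewers, \emph{Stable reduction of modular curves}, in: Modular curves and abelian varieties, Progr. Math. \textbf{224}, Birkh\"auser, 2004, 1--22.

\bibitem[Car86]{Car86} H.~Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. \textbf{59} (1986), 151--230.

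\bibitem[DR00]{DR00} M.~Dettweiler and S.~Reiter, \emph{An algorithm of Katz and its application to the inverse Galois problem}, J. Symbolic Comput. \textbf{30} (2000), 761--798.

\bibitem[EG18]{EG18} H.~Esnault and M.~Groechenig, \emph{Cohomologically rigid local systems and integrality}, Selecta Math. \textbf{24} (2018), 4279--4292.

\bibitem[EG20]{EG20} H.~Esnault and M.~Groechenig, \emph{Rigid connections and $F$-isocrystals}, Acta Math. \textbf{225} (2020), 103--158.

\bibitem[HOPS18]{HOPS18} D.~Harbater, A.~Obus, R.~Pries and K.~Stevenson, \emph{Abhyankar's conjectures in Galois theory: current status and future directions}, Bull. Amer. Math. Soc. \textbf{55} (2018), 239--287.

\bibitem[HL10]{HL10} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[Kat70]{Kat70} N.~M.~Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES \textbf{39} (1970), 175--232.

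\bibitem[Kat72]{Kat72} N.~M.~Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. \textbf{18} (1972), 1--118.

\bibitem[Kat73]{Kat73} N.~M.~Katz, \emph{$p$-adic properties of modular schemes and modular forms}, in: Modular functions of one variable III, Lecture Notes in Math. \textbf{350}, Springer, 1973, 69--190.

\bibitem[Kat96]{Kat96} N.~M.~Katz, \emph{Rigid local systems}, Ann. of Math. Stud. \textbf{139}, Princeton University Press, 1996.

\bibitem[Lan75]{Lan75} S.~G.~Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. \textbf{101} (1975), 88--110.

\bibitem[LS77]{LS77} H.~Lange and U.~Stuhler, \emph{Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe}, Math. Z. \textbf{156} (1977), 73--83.

\bibitem[Mac69]{Mac69} A.~M.~Macbeath, \emph{Generators of the linear fractional groups}, in: Number theory, Proc. Sympos. Pure Math. \textbf{12}, Amer. Math. Soc., 1969, 14--32.

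\bibitem[MS80]{MS80} V.~B.~Mehta and C.~S.~Seshadri, \emph{Moduli of vector bundles on curves with parabolic structures}, Math. Ann. \textbf{248} (1980), 205--239.

\bibitem[Obu17]{Obu17} A.~Obus, \emph{Good reduction of three-point Galois covers}, Algebr. Geom. \textbf{4} (2017), 247--262.

\bibitem[Oss08]{Oss08} B.~Osserman, \emph{Linear series and the existence of branched covers}, Compos. Math. \textbf{144} (2008), 89--106.

\bibitem[Ray99]{Ray99} M.~Raynaud, \emph{Sp\'ecialisation des rev\^etements en caract\'eristique $p>0$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{32} (1999), 87--126.

\bibitem[Sco77]{Sco77} L.~L.~Scott, \emph{Matrices and cohomology}, Ann. of Math. \textbf{105} (1977), 473--492.

\bibitem[Ses70]{Ses70} C.~S.~Seshadri, \emph{Moduli of $\pi$-vector bundles over an algebraic curve}, in: Questions on algebraic varieties (C.I.M.E., Varenna, 1969), Edizioni Cremonese, 1970, 139--260.

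\bibitem[SGA1]{SGA1} A.~Grothendieck and M.~Raynaud, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. \textbf{224}, Springer, 1971.

\bibitem[SV99]{SV99} K.~Strambach and H.~V\"olklein, \emph{On linearly rigid tuples}, J. Reine Angew. Math. \textbf{510} (1999), 57--62.

\bibitem[Tam03]{Tam03} A.~Tamagawa, \emph{On the tame fundamental groups of curves over algebraically closed fields of characteristic $>0$}, in: Galois groups and fundamental groups, MSRI Publ. \textbf{41}, Cambridge University Press, 2003, 47--105.

\bibitem[Wew03]{Wew03} S.~Wewers, \emph{Three point covers with bad reduction}, J. Amer. Math. Soc. \textbf{16} (2003), 991--1032.

\end{thebibliography}

\end{document}
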